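\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\JJ}{\mathbb J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Av}{\mathsf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\p}{\partial}
\newcommand{\np}{\nabla^\perp}
\newcommand{\tin}{\theta_{\mathrm{in}}}
\newcommand{\uin}{u_{\mathrm{in}}}
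\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Dissipation anomaly from a single force]{All scenarios of dissipation anomaly and anomalous dissipation from a single force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The loss of energy in the vanishing viscosity limit is described by two functions of time: the limit $D$ of the viscous dissipation, and the defect $A$ in the energy balance of the limiting Euler flow. Cheskidov (2023) exhibited several possible pairs $(D,A)$ for the 3D Navier-Stokes equations, using forces that depend on the viscosity. We construct one smooth initial datum of unit energy and one arbitrarily small force, independent of the viscosity and of class $C_tC^\alpha_x$ for all $\alpha<1$, with the following property. After an initial time layer, every pair with $D$ nondecreasing, $A$ upper semicontinuous, and $0\le D\le A\le1$ is attained, at every time, along some sequence of viscosities. Each pair is attained by a continuum of limiting solutions. In particular, the initial energy can be dissipated according to any continuous law, with strong convergence to the Euler flow.
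\end{abstract}

\maketitle

\section{Introduction}

Two kinds of energy loss can survive the limit of vanishing viscosity. The viscous dissipation may stay of order one, as in Kolmogorov's theory \cite{Kol41}, and the limiting Euler flow may violate the energy balance, as Onsager anticipated \cite{Ons49}. Following Cheskidov \cite{Che23}, we call the first \emph{dissipation anomaly} and the second \emph{anomalous dissipation}. The main theorem of \cite{Che23} shows that one family of forced Navier-Stokes solutions can combine them in several ways, depending on the subsequence. Here we obtain all combinations in which at most the initial energy is lost, and we do so with a force that does not change with the viscosity.

\subsection{Energy profiles in the limit of vanishing viscosity}

Consider
\begin{equation}\label{NSE}\tag{NSE}
\p_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu+f,\qquad \dv u^\nu=0,\qquad u^\nu(0)=\uin,
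\end{equation}
on $[0,2]\times\TT^3$, where $\TT=\RR/\ZZ$, $\|\uin\|_{L^2}=1$, and $f\in C([0,2];L^2)$ is divergence free. All the solutions in this paper are strong and satisfy the energy equality.

\begin{definition}
A sequence $\nu_j\to0$ \emph{generates} the pair $(D,A)$ on an interval $I\subset[0,2]$ if $u^{\nu_j}\to u$ in $C_w([0,2];L^2)$ and, for every $t\in I$,
\[
D(t)=\lim_{j\to\infty}2\nu_j\int_0^t\|\nabla u^{\nu_j}\|_{L^2}^2\,d\tau,\qquad A(t)=1+W(t)-\|u(t)\|_{L^2}^2,
\]
where $W(t)=2\int_0^t(f,u)\,d\tau$ is the work of the force.
\end{definition}

Thus $D$ measures the dissipation anomaly and $A$ the anomalous dissipation. The energies $\|u^{\nu_j}(t)\|_{L^2}^2$ converge to $1+W-D$, while the energy of the limit is $1+W-A$. Weak lower semicontinuity of the norm imposes the constraints
\begin{equation}\label{necessary}
D\text{ is nondecreasing},\qquad A\text{ is upper semicontinuous},\qquad 0\le D\le A\le1+W.
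\end{equation}
The six questions in \cite[Section 1.1]{Che23} concern the values of $D$ and $A$ at a given time, their continuity, and the number of limiting solutions. They lead to the following two.

\medskip\noindent{\bf Questions:}
\begin{enumerate}
\item Which pairs of functions satisfying \eqref{necessary} occur?
\item How many of them can occur for the same datum and the same force?
\end{enumerate}

\medskip
Theorem~\ref{thm:main} gives a datum and a force for which $W$ is arbitrarily small and every such pair with $A\le1$ occurs on $[1,2]$.

\subsection{Previous results}

\subsubsection{The forced Navier-Stokes equations}
Bru\`e and De Lellis \cite{BDL23} proved dissipation anomaly with forces $f^\nu$ converging in $C_tC_x^\alpha$ for all $\alpha<1$. They used $2+\frac12$ dimensional flows, as in \cite{JY21}, and asked whether the force can be independent of $\nu$ (Question 2.1) and whether the energy of the limit can be continuous (Question 2.3). For the same class of forces, Cheskidov \cite[Theorem 2.1]{Che23} constructed a family with $A=\one_{[1,2]}$ and two kinds of subsequences. Along the first kind, $D(1)$ is any number in $[0,1]$ and $D=1$ on $(1,2]$. Along the second, $D$ is absolutely continuous and $D(2)$ is any number in $[0,1)$. In the latter case the shape of $D$ is dictated by the heat equation. Another family in \cite{Che23} has countably many limiting solutions.

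Johansson and Sorella obtained dissipation anomaly with time independent forces and a limit with continuous energy, first in four dimensions \cite{JS23} and then in three \cite{JS24}. There the convergence to the limit is weak and the profile is not prescribed. Regularity near Onsager's threshold was reached in \cite{BCC24,CP25}, and stability under geometric perturbations was studied in \cite{Li26}. In all of these constructions the force depends on the viscosity.

\subsubsection{Passive scalars}
Dissipation anomaly for the advection-diffusion equation goes back to Drivas, Elgindi, Iyer, and Jeong \cite{DEIJ22}. See \cite{AV25,EL23} for general data and \cite{HR25} for total dissipation. Colombo, Crippa, and Sorella \cite{CCS23} showed that vanishing diffusivity need not select a solution. Huysmans and Titi \cite{HT23} constructed a bounded drift with uncountably many limit points, and another one for which the limit loses all its energy and later recovers it.

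\subsubsection{The method and its sources}
We build a planar flow that offers many opportunities to exchange fluid particles. A \emph{conveyor} brings two particles exponentially close to each other, waits, and takes them back. A tiny perturbation during the wait decides whether they trade places. Conveyors are nested without end, so that arbitrarily small perturbations can run any prescribed \emph{program} of exchanges. Each viscosity in a sequence is assigned its own program. To run it with a fixed force, we add oscillations to the Euler flow. They are damped at the given viscosity, and the part of the force that balances their Reynolds stress then acts as a feedback control.

Several ingredients are borrowed. Transport through a rearrangement of digits goes back to Aizenman \cite{Aiz78} and Depauw \cite{Dep03}. Alternating sawtooth shears are used in \cite{DEIJ22,EL23}, and random phases in \cite{Pie94}. Mixing followed by unmixing, with the viscosity placed between two scales, appears in \cite{CCS23,HT23,Che23}. Small scales are inserted in Lagrangian coordinates in \cite{AV25}. The generation of a stress by oscillations is the basic step of \cite{Shn97,DLS13}, and is related to the control method of \cite{AS05}. Controlling large scales by feedback while viscosity damps the rest is the principle of \cite{AOT14}.

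\section{Main results}

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$ and $\alpha_0\in(0,1)$. There exist an integer $N$, a sequence $\nu_k\to0$, and a divergence free force
\[
f\in\bigcap_{0<\alpha<1}C([0,2];C^\alpha(\TT^3)),\qquad \|f\|_{C([0,2];C^{\alpha_0})}\le\varepsilon,
\]
such that \eqref{NSE} with $\uin=(0,0,\sqrt2\sin2\pi Nx_2)$ has a unique Leray-Hopf solution for every $\nu>0$, this solution is strong, and the following hold.

\step{Classification of the profiles:} A pair of functions $(D,A)$ is generated on $[1,2]$ by a subsequence of $(\nu_k)$ if and only if
\begin{equation}\label{admissible}
D\text{ is nondecreasing},\qquad A\text{ is upper semicontinuous},\qquad 0\le D\le A\le1.
\end{equation}

\step{A continuum of limits for each pair:} For every pair satisfying \eqref{admissible} there are continuum many subsequences, with pairwise distinct limits $u$, that generate $(0,0)$ on $[0,1)$ and $(D,A)$ on $[1,2]$.

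\step{The limits:} Every limit point of $(u^{\nu_k})$ in $C_w([0,2];L^2)$ is a bounded weak solution of the Euler equations with force $f$ and datum $\uin$. The work $W$ is the same for all of them, and $0\le W\le4\varepsilon^2$.
\end{theorem}

The pairs in \cite[Theorem 2.1]{Che23} all satisfy \eqref{admissible}. So does $D=0$ together with the indicator function $A$ of any closed subset of $[1,2]$. At the other extreme we have the following.

\begin{corollary}\label{cor:strong}
Let $D:[0,2]\to[0,1]$ be continuous, nondecreasing, and zero on $[0,1]$. Along a subsequence of $(\nu_k)$ the solutions converge strongly in $C([0,2];L^2)$, and both the dissipation anomaly and the anomalous dissipation are equal to $D$.
\end{corollary}

For example, all of the initial energy can be dissipated at a constant rate on $[1,2]$, or according to the Cantor function. The same force thus has the properties asked for in Questions 2.1 and 2.3 of \cite{BDL23} and in Question 4 of \cite{Che23}.

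\begin{remark}
Some initial layer is necessary. Testing \eqref{NSE} with a smooth $\uin$ gives $(u(t),\uin)\ge1-Ct$, and hence $A(t)\le Ct$, with $C$ depending only on $\uin$ and $f$.
\end{remark}

\begin{remark}
The range $\alpha<1$ is optimal for horizontal forces independent of $x_3$. If such a force is Lipschitz in space, then the vorticity of the horizontal velocity is bounded uniformly in $\nu$. The horizontal limit satisfies the energy balance, the vertical one is renormalized by \cite{DL89}, and $D=A=0$.
\end{remark}

\begin{remark}
Unlike the limit in \cite[Theorem 2.1]{Che23}, our limits are not smooth on $[0,1)$, and they keep a small horizontal component with energy $W(t)$. For this reason the range $1<A\le1+W$ in \eqref{necessary} is not reached. If $A=1+W$ on $[1,2]$, then $u=0$ and hence $f=0$ there. So a single force could cover the whole range only by vanishing on $[1,2]$. We prove nothing about the unforced equations, nor about limits along viscosities other than $\nu_k$.
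\end{remark}

\section{Conveyors and reflections}\label{sec:blocks}

It is convenient to let time run over $[0,3]$. We take $u^\nu=(v^\nu,\theta^\nu)$ and $f=(\PP g,0)$ independent of $x_3$, where $\PP$ is the Leray projection on $\TT^2$. Then \eqref{NSE} becomes
\begin{equation}\label{system}
\begin{aligned}
\p_tv^\nu+\PP(v^\nu\cdot\nabla v^\nu)&=\nu\Delta v^\nu+\PP g,& v^\nu(0)&=0,\\
\p_t\theta^\nu+v^\nu\cdot\nabla\theta^\nu&=\nu\Delta\theta^\nu,&\theta^\nu(0)&=\tin.
\end{aligned}
\end{equation}
For bounded $g$ this system has a global strong solution, with $|\theta^\nu|\le\sqrt2$. By weak-strong uniqueness it is the only Leray-Hopf solution of \eqref{NSE}.

Norms are taken in space and, unless a time is indicated, uniformly in time. All diffeomorphisms are smooth and have Jacobian $1$. Their $C^n$ norms involve the derivatives of orders $1,\dots,n$. A \emph{drift} is a field $V$ with a smooth periodic stream function and $V(0)=0$. Its flow from time $s$ to time $t$ is $X_{s,t}$, and $X_t=X_{0,t}$. Put
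\[
\cE(V)=\p_tV+V\cdot\nabla V,\qquad D_t=\p_t+V\cdot\nabla,\qquad \np=(-\p_2,\p_1).
\]
Let $\JJ$ be the constant matrix with $\dv(\psi\JJ)=\np\psi$, and let $\np V$ be the matrix with rows $\np V_i$. From $\np(V\cdot\nabla\psi)=V\cdot\nabla\np\psi-\np\psi\cdot\nabla V$ and $\np\psi\cdot\nabla V=-\dv(\psi\np V)$ we get
\begin{equation}\label{increment}
\begin{split}
\cE(V+\np\psi)-\cE(V)&=\np D_t\psi+2\np\psi\cdot\nabla V+\np\psi\cdot\nabla\np\psi\\
&=\dv\big(D_t\psi\,\JJ-2\psi\np V+\np\psi\otimes\np\psi\big).
\end{split}
\end{equation}

A \emph{frame} for $V$ is a family $F_t=X_t\circ Y$, where $Y$ is a diffeomorphism. To \emph{insert} a stream function $h(t,y)$ in this frame is to replace $V$ by $V+\np\psi$, with $\psi=h\circ F_t^{-1}$. If $\Phi$ is the flow of $\np h$, then
\begin{equation}\label{insert}
D_t\psi=(\p_th)\circ F_t^{-1},\qquad\text{and the new flow from $s$ to $t$ is }F_t\circ\Phi_{s,t}\circ F_s^{-1}.
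\end{equation}
We say that $h$ has \emph{type} $(r,M)$ if $|\nabla^nh|+|\nabla^n\p_th|\le r^{2-n}M^{C_n}$ for all $n\ge0$, where $C_n$ depends only on $n$.

For a length $r=2^{-\Lambda}$, with $\Lambda$ a large integer, define
\[
\Gamma=2^{\lceil\Lambda^{1/4}\rceil},\qquad K=K(r)=2^{\lceil\Lambda^{1/2}\rceil},\qquad\delta=2^{-\lceil\Lambda^{3/4}\rceil},\qquad r'=2^{-K}r.
\]
As $r\to0$, each term of the list
\begin{equation}\label{hierarchy}
\Lambda,\quad\Gamma,\quad K,\quad\delta^{-1},\quad r^{-1},\quad K(r')
\end{equation}
is eventually smaller than any fixed positive power of the next one.

The first lemma contracts the vector $re_1$ to $r'e_1$. The contraction is exact, and every point is served by some conveyor.

\begin{lemma}[Conveyors]\label{l:conveyor}
For small $r$ there are $K^2$ stream functions $h_i$ on $[0,1]\times\TT^2$, of type $(r,K)$ and vanishing near $t=0,1$, and a partition of $\TT^2$ into sets $P_i$, such that the flows $\Phi^i_t$ and the maps $S_i=\Phi^i_1$ satisfy the following.
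\begin{enumerate}
\item[(a)] $P_i$ is a union of dyadic squares of side $r'$, and $S_i(y+re_1)=S_i(y)+r'e_1$ for $y\in P_i$.
\item[(b)] $P_i$ and the support of $h_i$ lie in a horizontal strip of area $2/K$. Moreover $|P_i\triangle Z_i|\le K^{-10}$, where $Z_i$ is a horizontal strip or is empty.
\item[(c)] There is $\chi_i:\TT^2\to[0,1]$ with $\|1-\chi_i\|_{L^1}\le K^{-10}$ such that, for every Lipschitz $\rho$,
\[
\big\|\nabla\big((\chi_i\rho)\circ(\Phi^i_t)^{-1}\big)\big\|_{L^\infty}\le CK\|\rho\|_{W^{1,\infty}}/r'.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=K^{-12}$ and $\ell=r/\eta$. Fix a smooth $1$-periodic function $\beta$ with $|\beta|+|\beta'|\le C$, $|\beta^{(n)}|\le C_n\eta^{-n}$, and $\beta''=1$ at distance at least $\eta$ from $\ZZ$. Given phases $\omega\in[0,1)^{4K}$, perform in succession the shears
\[
y_2\mapsto y_2+c_m\ell\beta'(y_1/\ell+\omega_m)\quad(m\text{ odd}),\qquad y_1\mapsto y_1+c_m\ell\beta'(y_2/\ell+\omega_m)\quad(m\text{ even}),
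\]
for $m=1,\dots,4K$, where $c_m$ runs periodically through $1,-\frac12,-2,\frac14$. Each shear is switched on and off smoothly within a time $1/(4K)$. The resulting stream function has type $(r,K)$, and no point moves by more than $CK\ell<\eta/4$.

Let $L_m$ be the linear shear obtained by setting $\beta''=1$. Then $L_4L_3L_2L_1=\operatorname{diag}(\frac12,2)$. Consequently products of consecutive $L_m$ and their inverses have norm at most $C2^K$, while $|L_m\cdots L_1e_1|\le2$ and $L_{4K}\cdots L_1re_1=r'e_1$. Let $d_m(y)$ be the distance from $\ZZ$ of the argument of $\beta'$ at the $m$th step of the orbit of $y$. Call a dyadic square of side $r'$ \emph{good} for $\omega$ if its center $y_*$ satisfies $d_m(y_*)\ge C_1\eta$ for all $m$, where $C_1$ is a large constant. Take $y$ in a good square. By induction on $m$, the differences between the orbits of $y_*$, $y$, and $y+re_1$ evolve by the matrices $L_m$ and stay below $Cr=C\eta\ell$. Hence the identity in (a) holds at $y$.

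Choose the phases independently and uniformly. The position before step $m$ does not depend on $\omega_m$, so a given square fails to be good with probability at most $8C_1K\eta\le K^{-10}$. Thus for any collection of squares there is $\omega$ for which at most a fraction $K^{-10}$ of them fail. Choose $\omega^1$ in this way for all squares, $\omega^2$ for those that fail for $\omega^1$, and so on. There are at most $16^K<K^{10K}$ squares, so each is good for one of $\omega^1,\dots,\omega^K$.

Divide $\TT^2$ into $K$ equal horizontal strips $Z$, and let $i=(Z,l)$ with $1\le l\le K$. Define $h_i$ as the stream function with phases $\omega^l$, multiplied by a cutoff in $y_2$ that equals $1$ within distance $\eta$ of $Z$ and $0$ beyond distance $2\eta$. The cutoff does not affect orbits that start within $\eta/2$ of $Z$. Let $P_i$ be the union of the squares in $Z$ for which $\omega^l$ is the first good choice. Then (a) and (b) hold, with $Z_i=Z$ if $l=1$ and $Z_i=\emptyset$ otherwise.

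For (c), take a Lipschitz $\chi_0$ with values in $[0,1]$, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$, and put
\[
\chi_i=\chi_0\Big(\frac{\dist(\cdot,Z)}\eta\Big)+\Big(1-\frac{2\dist(\cdot,Z)}\eta\Big)_+\prod_{m=1}^{4K}\chi_0\Big(\frac{d_m}\eta\Big).
\]
Since shears preserve area, $\|1-\chi_i\|_{L^1}\le CK\eta$. On the support of the first term the flow is the identity. On the support of the second it is locally affine, and its linear part is a product of the $L_m$, with the last shear only partly performed. There $(\Phi_t^i)^{-1}$ has derivative at most $C2^K$, and each $\eta^{-1}d_m\circ(\Phi^i_t)^{-1}$ has gradient at most $C2^K/(\eta\ell)=C/r'$. The product rule gives (c).
\end{proof}

\begin{lemma}[Point reflections]\label{l:reflect}
For every integer $m\ge8$ there is $h\in C_c^\infty((-1,1)^2)$ with $|\nabla^nh|\le m^{C_n}$ whose flow $\Phi_t$ is $Cm$-Lipschitz for $|t|\le1$, and satisfies $\Phi_1(y)=-y$ outside a subset of the square of area $C/m$.
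\end{lemma}

\begin{proof}
The function $H=(y_1^{2m}+y_2^{2m})^{1/m}$ is even and $2$-homogeneous. So all orbits of its Hamiltonian flow $\Theta_t$ have the same period $T=|\{H\le1\}|\le4$, and $\Theta_{T/2}=-\mathrm{id}$. The derivative $\nabla\Theta_t(y)$ sends the vectors $y$ and $\np H(y)$ to the corresponding vectors at $\Theta_t(y)$. These vectors have length $O(|y|)$ and determinant $2H\ge|y|^2$, so $|\nabla\Theta_t|\le C$. Take $h=\frac T2\zeta(H)$, where $\zeta(1)=0$ and $\zeta'$ is a standard cutoff, equal to $1$ on $[\frac2m,1-\frac2m]$ and supported in $[\frac1m,1-\frac1m]$. Its flow is $y\mapsto\Theta_{tT\zeta'(H(y))/2}(y)$. The claims follow, since $\max_iy_i^2\le H\le2^{1/m}\max_iy_i^2$.
\end{proof}

Let $\cS(t,s)$ be the solution operator of the advection-diffusion equation with drift $V$ and diffusivity $\nu$. It is a contraction in every $L^p$. We use two standard estimates.

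\begin{lemma}\label{l:AD}
{\rm(a)} If $|\nabla(\tilde\rho\circ X_{s,\tau}^{-1})|\le G$ for $\tau\in[s,t]$, then for every $\rho$,
\[
\|\cS(t,s)\rho-\rho\circ X_{s,t}^{-1}\|_{L^1}\le2\|\rho-\tilde\rho\|_{L^1}+G\sqrt{\nu(t-s)}.
\]
{\rm(b)} If $|(\rho,\phi)|\le\kappa\|\nabla\phi\|_{L^2}$ for all $\phi\in H^1$, then $\|\cS(t,s)\rho\|_{L^2}\le\kappa e^{(t-s)\|\nabla V\|_{L^\infty}}(\nu(t-s))^{-1/2}$.
\end{lemma}

\begin{proof}
The difference $e$ between the viscous and inviscid evolutions of $\tilde\rho$ satisfies $\frac d{d\tau}\|e\|_{L^2}^2\le\nu G^2/2$, which gives (a). For (b), solve the adjoint equation backward from a unit vector of $L^2$ at time $t$. By the energy equality, $\|\nabla\phi\|_{L^2}^2\le(\nu(t-s))^{-1}$ at some intermediate time. From then on $\|\nabla\phi\|_{L^2}$ grows at most at the exponential rate $\|\nabla V\|_{L^\infty}$.
\end{proof}

\section{Feedback through damped oscillations}\label{sec:feedback}

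We want one force to drive an inviscid fluid along a drift $V$, and a viscous fluid along a nearby drift $B$. The next lemma achieves this after a small change in both. It is stated for unit viscosity on a large torus. Its constants do not depend on the length of the time interval, because the accumulated error is removed in every unit of time.

\begin{lemma}\label{l:feedback}
Let $\delta$ be small, let $L\ge2$ satisfy $L/\delta\in\ZZ$ and $\log L\le(\log\delta)^2$, and let $T$ be a positive integer. Suppose that drifts $V,B$ on $[0,T]\times(\RR/L\ZZ)^2$ satisfy
\[
\cE(V)-\cE(B)+\Delta B=\dv R,\qquad\|\nabla V\|_{C^3}+\|R\|_{C^1}\le\delta^3,\qquad\|V-B\|_{C^1}\le\delta.
\]
Let $X_t$ be the flow of $V$. Then there is a drift $\tilde V$, with flow $\Xi_t\circ X_t$, such that
\begin{equation}\label{fb1}
|\tilde V-V|+|\Xi_t-\mathrm{id}|\le C\delta,\qquad\|\tilde V-V\|_{C^2}+\|\Xi_t^{\pm1}\|_{C^3}\le C\delta^{-2},\qquad\|\cE(\tilde V)-\cE(V)\|_{C^1}\le C.
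\end{equation}
Moreover, the solution of the 2D Navier-Stokes equations with unit viscosity, zero datum, and force $\cE(\tilde V)$ is $B+\np\varphi$, where
\begin{equation}\label{fb2}
\|\varphi\|_{C^1}\le\delta^2,\qquad\|\varphi\|_{C^2}\le1.
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\lesssim$ allows a constant times a fixed power of $|\log\delta|$, and $\|\cdot\|_n$ is the $C^{n,1/4}$ norm. Double Riesz transforms are bounded in these norms by $C\log L\lesssim1$, because only $O(\log L)$ Littlewood-Paley blocks lie below frequency $1$.

We look for $\tilde V=V+\np\Psi$. By \eqref{increment}, the deviation $z=\np\varphi$ of the viscous solution from $B$ is the solution of
\begin{equation}\label{zeq}
\begin{gathered}
\p_tz-\Delta z+\PP\dv(B\otimes z+z\otimes B+z\otimes z)=\PP\dv M,\\
M=R+D_t\Psi\,\JJ-2\Psi\np V+\np\Psi\otimes\np\Psi.
\end{gathered}
\end{equation}

\step{An equation for the stress.} Given a matrix field $\Sigma$, write $\dv\Sigma=\np\varphi+\nabla\varpi$ and $z=\np\varphi$. Here $\varphi$ and $\varpi$ are combinations of double Riesz transforms of the entries of $\Sigma$. Since $\dv V=0$,
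\[
V\cdot\nabla z_i=\big(\dv(V\cdot\nabla\Sigma)\big)_i-\p_i(V\cdot\nabla\varpi)+\p_k\big(\varpi\,\p_iV_k-\Sigma_{ij}\p_jV_k\big).
\]
Also $z\cdot\nabla V=-\dv(\varphi\np V)$. Hence $\PP\dv(V\otimes z+z\otimes V)=\PP\dv(V\cdot\nabla\Sigma+Q\Sigma)$, where $Q$ is linear and $\|Q\Sigma\|_0\lesssim\delta^3\|\Sigma\|_0$. Therefore $z=\PP\dv\Sigma$ solves \eqref{zeq} provided that
\begin{equation}\label{Seq}
(D_t-\Delta)\Sigma+Q\Sigma+(B-V)\otimes z+z\otimes(B-V)+z\otimes z=M
\end{equation}
holds up to a matrix that is constant in space.

We proceed by induction over unit time intervals, with the hypothesis $\|\varphi\|_2\le\delta^{5/2}$ at integer times. It holds at time zero. To simplify notation, shift the current interval to $[0,1]$.

\step{Choice of the oscillations.} Let $\xi_1=(1,0)$, $\xi_2=(0,1)$, $\xi_3=(1,1)$, and $N_i=\xi_i^\perp\otimes\xi_i^\perp/|\xi_i|^2$. These three matrices span the symmetric matrices. At time $0$, expand
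\[
\Delta^{-1}(\nabla z+\nabla z^{T})=\sum_ic_iN_i.
\]
The divergence of this matrix is $z(0)$, and $\|c_i\|_2\lesssim\delta^{5/2}$. Fix $\gamma_1,\gamma_2,\gamma_3\in C_c^\infty((\frac14,\frac34))$ with disjoint supports, $\int\gamma_i=0$, and $\int\gamma_i^2=1$. Define $b_i$ and $s_i$ by
\[
\hat b_i(\xi)=\Big(\int\gamma_i(\tau)^2e^{\tau|\xi|^2}d\tau\Big)^{-1}\hat c_i(\xi),\qquad s_i(t)=e^{t\Delta}c_i-\int_0^t\gamma_i(\tau)^2e^{(t-\tau)\Delta}b_i\,d\tau.
\]
The multiplier is a Schwartz function on $\RR^2$, so $\|b_i\|_{C^n}\lesssim\delta^{5/2}$ for each fixed $n$. Furthermore,
\[
(\p_t-\Delta)s_i=-\gamma_i^2b_i,\qquad s_i(0)=c_i,\qquad s_i(1)=0,\qquad\|s_i\|_2\lesssim\delta^{5/2}.
\]
With $\lambda=2\pi/\delta$, put
\[
\psi_i(y)=\sqrt{2(\delta^2-b_i(y))}\ \frac{\sin(\lambda\xi_i\cdot y)}{\lambda|\xi_i|},\qquad\Psi=\sum_i\gamma_i(t)\,\psi_i\circ X_{0,t}^{-1}.
\]
Then $|\nabla^n\psi_i|\le C\delta^{2-n}$ for $n\le5$, and $\|\nabla X_{0,t}^{\pm1}-\mathrm{Id}\|_{C^2}\le C\delta^3$. The flow $\Phi_t$ of $\sum\gamma_i\np\psi_i$ returns to the identity after each of the three pulses, since $\int\gamma_i=0$ and we may take the supports in three disjoint intervals. By \eqref{insert}, $\Xi_t=X_{0,t}\circ\Phi_t\circ X_{0,t}^{-1}$. The derivatives of $\Phi_t^{\pm1}$ of order $1\le n\le3$ are $O(\delta^{1-n})$. Together with \eqref{increment}, this gives \eqref{fb1}.

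\step{An approximate solution.} Up to an error $O(\delta^{11/4})$ in $\|\cdot\|_0$,
\[
\gamma_i'\psi_i\JJ+\gamma_i^2\np\psi_i\otimes\np\psi_i=\gamma_i^2\delta^2N_i-\gamma_i^2b_iN_i+\Big[\gamma_i'\psi_i\JJ+\gamma_i^2(\delta^2-b_i)\cos(2\lambda\xi_i\cdot y)N_i\Big].
\]
The first term on the right is constant in space. Each of the two terms in brackets is a wave of frequency comparable to $\delta^{-1}$, whose amplitude is $O(\delta^2)$ together with its derivatives. Divide each wave by the square of its frequency, and let $O$ be the sum of the six results. Then $(\p_t-\Delta)O$ is the sum of the brackets up to $O(\delta^{11/4})$ in $\|\cdot\|_0$. Also $\|O\|_1\le C\delta^{11/4}$, $\|O\|_2\le C\delta^{7/4}$, and $O=0$ at $t=0,1$. Set
\[
\bar\Sigma=\Big(\sum_is_iN_i+O\Big)\circ X_{0,t}^{-1}.
\]
The change of variables turns $\p_t$ into $D_t$. The errors that it makes in $\Delta\bar\Sigma$ and $\np\Psi\otimes\np\Psi$ are $O(\delta^3)$ in $\|\cdot\|_0$, as are the terms $R$ and $\Psi\np V$. So, up to a constant matrix,
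\[
(D_t-\Delta)\bar\Sigma=M-G,\qquad\|G\|_0\lesssim\delta^{11/4},\qquad\|\bar\Sigma\|_1\lesssim\delta^{5/2},\qquad\|\bar\Sigma\|_2\lesssim\delta^{7/4},
\]
with $\dv\bar\Sigma(0)=z(0)$ and $\bar\Sigma(1)=0$.

\step{The remainder.} We solve \eqref{Seq} with $\Sigma=\bar\Sigma+\Sigma'$, that is,
\[
(D_t-\Delta)\Sigma'=G-Q\Sigma-(B-V)\otimes z-z\otimes(B-V)-z\otimes z,\qquad\Sigma'(0)=0.
\]
In the coordinates $y=X_{0,t}^{-1}(x)$, the operator $D_t-\Delta$ is the heat operator plus terms whose coefficients are $O(\delta^3)$ in $C^1$. The Schauder estimate for the heat equation therefore gives $\|\Sigma'\|_2\le C\|(D_t-\Delta)\Sigma'\|_0$ on $[0,1]$, with $C$ independent of $L$. On the ball $\|\Sigma'\|_2\le\delta^{8/3}$ we have $\|z\|_0\lesssim\delta^{5/2}$. So the right-hand side has norm $\lesssim\delta^{11/4}$ and Lipschitz constant $\lesssim\delta$. The contraction principle yields a solution in this ball. By uniqueness for the 2D Navier-Stokes equations, $z=\PP\dv\Sigma$ is the actual deviation.

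It follows that $\|\varphi\|_1\lesssim\delta^{5/2}$ and $\|\varphi\|_2\lesssim\delta^{7/4}$ on $[0,1]$, which gives \eqref{fb2}. Since $\bar\Sigma(1)=0$, we also have $\|\varphi(1)\|_2\lesssim\delta^{8/3}$. This is below $\delta^{5/2}$ for small $\delta$, and the induction closes.
\end{proof}

\section{Construction of the force}\label{sec:force}

Fix a small dyadic length $r_0$, and set
\[
K_j=K(r_j),\qquad r_{j+1}=2^{-K_j}r_j,\qquad\tin(a)=\sqrt2\sin(\pi a_2/r_0).
\]
We write $a\in\TT^2$ for Lagrangian labels. Let $J_0$ be the involution that flips the binary digit of $a_2$ of weight $r_0$. For $k\ge1$, the involution $J_k$ flips a binary digit of $a_1$, to be chosen below, whose weight decreases strictly with $k$. Let $H_k$ be the set where the digit flipped by $J_k$ is $0$. The $J_k$ commute. The datum $\tin$ is odd under $J_0$ and invariant under the others.

\subsection{Slots and their refinement}

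\begin{definition}
A \emph{slot} of level $j$ and generation $k$ is a triple $\sigma=(I_\sigma,Y_\sigma,U_\sigma)$, consisting of a compact interval in $(0,3)$, a diffeomorphism of $\TT^2$, and a set $U_\sigma\subset H_k$ of finite perimeter, such that
\begin{equation}\label{slot}
Y_\sigma^{-1}(J_ka)=Y_\sigma^{-1}(a)+r_je_1,\qquad a\in U_\sigma.
\end{equation}
A \emph{configuration} of level $j$ is a drift $V$ together with finitely many slots of level $j$ with disjoint intervals, such that the following are at most $K_j$: the number of slots, $|I_\sigma|^{-1}$, $\|V\|_{C^2}$, and $\|F_{\sigma,t}^{\pm1}\|_{C^3}$ for $t\in I_\sigma$. Here $F_{\sigma,t}=X_t\circ Y_\sigma$ is the frame of the slot.
\end{definition}

To \emph{refine} a configuration, apply Lemma~\ref{l:conveyor} with $r=r_j$, and divide each $I_\sigma$ into $K_j^2$ equal subintervals. On the $i$th subinterval, insert in the frame $F_{\sigma,t}$ the stream function that runs the $i$th conveyor during the first third, vanishes during the middle third, and runs the conveyor backward during the last third. Then replace $\sigma$ by its \emph{children}
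\[
\big(\text{middle third of the $i$th subinterval},\quad Y_\sigma\circ S_i^{-1},\quad U_\sigma\cap Y_\sigma(P_i)\big),\qquad1\le i\le K_j^2.
\]
By Lemma~\ref{l:conveyor}(a), they are slots of level $j+1$ and of the same generation. Let $V'$ and $X'$ be the new drift and flow. From \eqref{increment}, \eqref{insert}, and Lemma~\ref{l:conveyor}(b) we read off the following.
\begin{enumerate}
\item[(R1)] $\|V'-V\|_{C^\alpha}+\|\cE(V')-\cE(V)\|_{C^\alpha}\le r_j^{1-\alpha}K_j^C$ for $0\le\alpha\le1$, and $\|V'\|_{C^2}\le r_j^{-1}K_j^C$, with $C$ absolute.
\item[(R2)] $X'_t=X_t$ for $t$ outside the intervals $I_\sigma$. For every $t$, the inverses of these two maps agree outside a set of area $2/K_j$.
\item[(R3)] Each child has the same frame as its parent. The sets of the children partition $U_\sigma$, and each has area at most $2/K_j$. The total length of the intervals is divided by $3$.
\end{enumerate}
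All the quantities in the definition are now at most $r_j^{-2}\le K_{j+1}/2$. So we obtain a configuration of level $j+1$.

\subsection{Programs}

Every slot will descend from a \emph{root}, which is a slot $\iota$ with $U_\iota=H_k$, where $k$ is its generation. An \emph{exchange} with weight $p\in[0,1]$ on a pair of labels $(a,J_ka)$ replaces the values $(\vartheta_1,\vartheta_2)$ of a function at these labels by
\[
\big((1-p)\vartheta_1+p\vartheta_2,\ p\vartheta_1+(1-p)\vartheta_2\big).
\]
A \emph{program} $p$ assigns measurable weights $p_\iota:\TT^2\to[0,1]$ to finitely many roots, and the weight $0$ to the others. It is \emph{simple} if the weights are rational and constant on the squares of some dyadic grid.

Given the slots of level $j$, define $\vartheta_t^{p,j}$ as follows. Start from $\tin$. At the left endpoint of $I_\sigma$, perform the exchange with weight $p_\iota(a)$ on every pair $(a,J_ka)$ with $a\in U_\sigma$, where $\iota$ is the root of $\sigma$. Each such operation is a contraction in $L^1$ and in $L^\infty$.

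\begin{proposition}\label{p:stage}
Fix a configuration and a simple program $p$. Let $V_j$ and $X^j$ be the drifts and flows obtained by repeated refinement. For large $j$, let $\Lambda,\Gamma,K,\delta$ be associated with $r=r_j$, and put $\nu=r^2\Gamma^{-6}$. Then there is a drift $\tilde V$, with flow $\tilde X$, that forms a configuration with the slots of level $j+1$ and satisfies the following as $j\to\infty$.
\begin{enumerate}
\item[(a)] $\|\tilde V-V_{j+1}\|_{C^0}\le r^{1-o(1)}$, $\ \|\cE(\tilde V)-\cE(V_{j+1})\|_{C^\alpha}\le r^{1-\alpha-o(1)}$ for $0\le\alpha\le1$, and
\[
\sup_t\int_{\TT^2}\dist\big(\tilde X_t^{-1},(X_t^{j+1})^{-1}\big)\,dx\to0.
\]
\item[(b)] Uniformly over $g$ with $\|g-\cE(\tilde V)\|_{L^\infty}\le2^{-K/4}$, the solution of \eqref{system} satisfies
\[
\sup_t\|v^\nu-\tilde V\|_{L^2}+\nu\int_0^3\|\nabla v^\nu\|_{L^2}^2\,dt+\sup_t\big\|\theta^\nu(t)-\vartheta^{p,j}_t\circ(X_t^j)^{-1}\big\|_{L^2}\to0.
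\]
\end{enumerate}
\end{proposition}

\begin{proof}
Constants may now depend on the given configuration and on $p$, but not on $j$. Write
\[
K_-=K_{j-1},\qquad\vartheta_t=\vartheta_t^{p,j},\qquad\rho_t=\vartheta_t\circ(X^j_t)^{-1}.
\]
There are at most $K_-^3$ slots of level $j$. We first construct a drift $B$ that runs the program at diffusivity $\nu$, and then apply the feedback lemma.

\step{The earlier levels are coarse.} By the definition of the scales,
\[
K_-\le\Lambda,\qquad K_{j-2}\le\log_2(1/r_{j-1})\le(\log_2\Lambda)^2.
\]
Hence $K_-$, $r_{j-1}^{-1}$, and $\exp(K_{j-2}^C)$ are all $\Gamma^{o(1)}$. By (R3) the frames and their inverses are bounded in every $C^n$, so $\|V_j\|_{C^n}\le\Gamma^{o(1)}$ for each $n$. By (R1) and Gr\"onwall's inequality, the maps $(X_t^l)^{\pm1}$ with $l\le j-1$ have Lipschitz constants $\Gamma^{o(1)}$. The same is then true of the maps $Y_\sigma^{\pm1}$ at these levels. A union of dyadic squares of side $r_l$ has perimeter at most $4/r_l$, so the sets $U_\sigma$ of level $j-1$ have perimeter $\Gamma^{o(1)}$.

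We claim that for every $t$ there is $\tilde\vartheta$ with
\begin{equation}\label{coarse}
\|\vartheta_t-\tilde\vartheta\|_{L^1}\le CK_-^{-7},\qquad\|\tilde\vartheta\|_{W^{1,\infty}}\le C\Gamma.
\end{equation}
In the last refinement, replace the sets $U_\sigma\cap Y_\sigma(P_i)$ by $U_\sigma\cap Y_\sigma(Z_i)$. This changes $\vartheta_t$ by at most $CK_-^3K_-^{-10}$ in $L^1$. The modified function has the form $c\,\tin$ with $|c|\le1$. Consider the modified sets, the squares on which $p$ is constant, and their images under the finite group generated by the $J_k$ in use. These are $\Gamma^{o(1)}$ sets of perimeter $\Gamma^{o(1)}$, and $c(a)$ depends only on which of them contain $a$. So $c\,\tin$ has total variation $\Gamma^{o(1)}$, and mollification at scale $1/\Gamma$ gives \eqref{coarse}.

\step{Between the exchanges.} Cut $[0,3]$ at the exchange times and at the endpoints of the subintervals used in the last refinement. This gives $O(K_-^3)$ pieces. On each of them $\rho_t$ is within $CK_-^{-7}$ in $L^1$ of a function that is transported by $V_j$ and has gradient at most $\Gamma^2/r$. Indeed, outside the subintervals we can take $\tilde\vartheta\circ(X_t^{j-1})^{-1}$. On the $i$th subinterval of a slot $\sigma$ of level $j-1$ we have $X^j_t=F_{\sigma,t}\circ\Phi^i_{\tau(t)}\circ Y_\sigma^{-1}$ for some $\tau(t)\in[0,1]$. By Lemma~\ref{l:conveyor}(c) we can take
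\[
\big(\chi_i\cdot(\tilde\vartheta\circ Y_\sigma)\big)\circ(\Phi^i_{\tau(t)})^{-1}\circ F_{\sigma,t}^{-1}.
\]
Since $\sqrt\nu\,\Gamma^2/r=1/\Gamma$, Lemma~\ref{l:AD}(a) for the drift $V_j$ gives
\begin{equation}\label{between}
\|\cS(t,s)\rho_s-\rho_t\|_{L^1}\le CK_-^{-7}\qquad\text{for $s<t$ in the same piece.}
\end{equation}

\step{Performing an exchange.} Let $\sigma$ be a slot of level $j$, with root $\iota$, frame $F_t$, and left endpoint $t_0$. Put $e=re_1$, $\rho^\pm=\vartheta_{t_0\pm}\circ Y_\sigma$, and $q=(p_\iota\one_{U_\sigma})\circ Y_\sigma$. By \eqref{slot}, $q+q(\cdot-e)\le1$ and $\rho^+=T\rho^-$, where
\[
T\rho=\rho+q\,\big(\rho(\cdot+e)-\rho\big)+q(\cdot-e)\big(\rho(\cdot-e)-\rho\big).
\]
By Lemma~\ref{l:conveyor}(b), $q$ is supported in a horizontal strip of area $2/K_-$. Let $\Av$ be the averaging over the dyadic squares $Q$ of side $d=r\Gamma^{-5}$, and let $q_Q$ be the mean of $q$ on $Q$. The previous step shows that $\|\rho^\pm-\Av\rho^\pm\|_{L^1}\le CK_-^{-7}$.

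For each $Q$ with $q_Q>0$, take the rectangle spanned by $Q$ and $Q+e$ and reflect it through its center. Then reflect the smaller rectangle obtained by removing a piece of width $q_Qd$ from each end. The net effect is to swap the two end pieces. The end pieces for different $Q$ are disjoint, because $q_Q+q_{Q-e}\le1$. So the product $\Pi$ of all these swaps is an involution, and $\Av((\Av\rho^-)\circ\Pi)=\Av T\Av\rho^-$. It follows that
\begin{equation}\label{swap}
\|(\Av\rho^-)\circ\Pi-\rho^+-\rho^{\rm osc}\|_{L^1}\le CK_-^{-7},\qquad\rho^{\rm osc}:=(1-\Av)\big((\Av\rho^-)\circ\Pi\big).
\end{equation}

Group the squares by their abscissa modulo $2r$. This writes $\Pi$ as a composition of $4\Gamma^5$ maps, each of which reflects disjoint rectangles of height $d$ and length between $r/2$ and $2r$. Replace each map by the flow of Lemma~\ref{l:reflect} with $m=\Gamma^7$, transferred affinely to the rectangles and run smoothly within a time $\Gamma^{-70}$. This flow is $C\Gamma^{12}$-Lipschitz, and it ends at the desired map outside a set of area $C\Gamma^{-7}$. The concatenated stream function has type $(r,\Gamma)$. Insert it in the frame $F_t$ on an interval $[t_0,t_1]$, and then wait until $t_2=t_1+1/\Gamma$. Note that $t_2\in I_\sigma$, since $|I_\sigma|\ge K_-^{-3}/3$. Doing this for all slots of level $j$ defines $B$. From now on $\cS$ refers to the drift $B$.

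Apply the exact reflections successively to $\Av\rho^-$. Its total variation is at most $C/d$, and each map adds at most $C/d$. So every intermediate function has variation at most $C\Gamma^{10}/r$, and is within $C\Gamma^{-8}$ in $L^1$ of a function with gradient at most $C\Gamma^{18}/r$. By Lemma~\ref{l:AD}(a) with $G=C\Gamma^{30}/r$, each of the $4\Gamma^5$ steps makes an error of at most $C\Gamma^{-7}$. Hence
\[
\big\|\cS(t_1,t_0)\big((\Av\rho^-)\circ F_{t_0}^{-1}\big)-(\Av\rho^-)\circ\Pi\circ F_{t_1}^{-1}\big\|_{L^1}\le C\Gamma^{-2}.
\]
The function $\rho^{\rm osc}$ is bounded and has mean zero on each $Q$. By the Poincar\'e inequality and Lemma~\ref{l:AD}(b),
\[
\|\cS(t_2,t_1)(\rho^{\rm osc}\circ F_{t_1}^{-1})\|_{L^2}\le Cd\,(\nu/\Gamma)^{-1/2}=C\Gamma^{-3/2}.
\]
Combining these bounds with \eqref{between} and \eqref{swap}, we obtain $\|\cS(t_2,t_0)\rho_{t_0-}-\rho_{t_2}\|_{L^1}\le CK_-^{-7}$. At times inside $[t_0,t_2]$ the corresponding error is at most $C/K_-$, because the reflections, $\rho^{\rm osc}$, and $\rho^+-\rho^-$ are supported in a strip of area $3/K_-$.

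Let $\theta^B(t)=\cS(t,0)\tin$. Since $\cS$ is a contraction, the errors of the $O(K_-^3)$ completed steps add up, and
\begin{equation}\label{thetaB}
\sup_t\|\theta^B(t)-\rho_t\|_{L^1}\le CK_-^{-4}+CK_-^{-1}\to0.
\end{equation}
The functions are bounded, so the convergence also holds in $L^2$.

\step{Applying the feedback.} Both $B$ and $V_{j+1}$ are obtained from $V_j$ by inserting stream functions of type $(r,K)$. By \eqref{increment} and \eqref{insert}, $\cE(V_{j+1})-\cE(B)+\nu\Delta B=\dv R$, where
\[
|\nabla^nR|\le r^{2-n}K^C,\qquad|\nabla^n(V_{j+1}-B)|\le r^{1-n}K^C,\qquad|\nabla^{n+1}V_{j+1}|\le r^{-n}K^C,\qquad0\le n\le3.
\]
Measure time in units of $\delta^4$ and length in units of $\delta^2\sqrt\nu\le r$. The viscosity becomes $1$, the unit of velocity is $\delta^{-2}\sqrt\nu$, and the side of the torus is a power of $2$ with $\log L\le C\Lambda$. Since $r/\sqrt\nu=\Gamma^3$, the three bounds become $\delta^4K^C$, $\delta^2K^C$, and $\delta^4K^C$. By \eqref{hierarchy}, Lemma~\ref{l:feedback} applies with $V=V_{j+1}$ and $T=3\delta^{-4}$. Let $\tilde V$ be the resulting drift, in the original units.

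The first two estimates in (a) follow from \eqref{fb1} and interpolation. We also get $|\Xi_t-\mathrm{id}|\le r$ and $\|\tilde V\|_{C^2}+\|\Xi_t^{\pm1}\|_{C^3}\le r^{-3}$. The new frames are $\Xi_t\circ F_{\sigma,t}$, so by \eqref{hierarchy} we have a configuration of level $j+1$. By (R2), $(X_t^{j+1})^{-1}$ agrees with the $\Gamma$-Lipschitz map $(X_t^{j-1})^{-1}$ outside a set of area $C/K_-$. So the integral in (a) is at most $C/K_-+r\Gamma$.

\step{Changing the force.} By \eqref{fb2}, the viscous velocity with force $\cE(\tilde V)$ is $B+z$, where
\[
z=\np\varphi,\qquad|\varphi|\le\delta^2\nu,\qquad|z|\le\sqrt\nu,\qquad|\nabla z|\le\delta^{-4}.
\]
Write $v^\nu=B+z+z'$. Since $|\nabla B|\le\Gamma^C$,
\[
\frac12\frac d{dt}\|z'\|_{L^2}^2+\nu\|\nabla z'\|_{L^2}^2\le\Gamma^C\|z'\|_{L^2}^2+\sqrt\nu\,\|z'\|_{L^2}\|\nabla z'\|_{L^2}+2^{-K/4}\|z'\|_{L^2}.
\]
Therefore, by \eqref{hierarchy},
\[
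\sup_t\|z'\|_{L^2}^2+\nu\int_0^3\|\nabla z'\|_{L^2}^2\,dt\le e^{\Gamma^C}2^{-K/2}=o(\nu).
\]
As $\nu\delta^{-8}\to0$ and $\|B-\tilde V\|_{C^0}\to0$, the first two terms in (b) tend to zero. Finally,
\[
(\p_t+B\cdot\nabla-\nu\Delta)(\theta^\nu-\theta^B)=\dv\big(\varphi\np\theta^\nu-z'\theta^\nu\big).
\]
The energy estimate and the bound $2\nu\int_0^3\|\nabla\theta^\nu\|_{L^2}^2dt\le1$ give
\[
\sup_t\|\theta^\nu-\theta^B\|_{L^2}^2\le\frac1\nu\int_0^3\big(\delta^4\nu^2\|\nabla\theta^\nu\|_{L^2}^2+2\|z'\|_{L^2}^2\big)\,dt\to0.
\]
Together with \eqref{thetaB}, this proves (b).
\end{proof}

\subsection{The iteration}\label{sec:iteration}

Start at level $0$ with $V=0$ and one root of generation $0$. Its interval is $[\frac14,\frac12]$, and its diffeomorphism is $Y(y_1,y_2)=(-y_2,y_1)$. The roots of generation $k\ge1$ will be indexed by pairs $(k,i)$. Fix in advance a sequence $p^1,p^2,\dots$ in which every simple program appears infinitely often. Weights attached to roots that are not present are ignored. Stage $k\ge1$ has two parts.

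\step{New roots.} Choose a dyadic mesh $\mu_k\le\mu_{k-1}/2$, where $\mu_0=\frac14$, such that $12\mu_k$ is less than the distance between any two of the present intervals. Refine until the intervals have total length less than $\mu_k$. Then choose nondegenerate compact intervals
\[
I_{k,i}\subset\big((i-1)\mu_k,\,i\mu_k\big),\qquad1\le i\le3/\mu_k,
\]
disjoint from them. By (R2), further refinements do not change $X_t$ on $I_{k,i}$. So after refining to a high enough level $j$, we can add the roots $(I_{k,i},\mathrm{id},H_k)$ and still have a configuration. Here we choose $J_k$ to flip the digit of $a_1$ of weight $r_j$.

\step{A new viscosity.} Apply Proposition~\ref{p:stage} with the program $p^k$, pass to the configuration with drift $\tilde V$, and call the viscosity $\nu_k$. Take $j$ so large that:
\begin{itemize}
\item the integral in (a) and the sum in (b) are at most $2^{-k}$;
\item both increments in (a) are at most $r_j^{1/2}$ in $C^0$;
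\item the increment of the force is at most $2^{-k}r_0$ in $C^\alpha$, where $\alpha=\max(\alpha_0,1-\frac1k)$.
\end{itemize}

\medskip
By (R1) and these choices, the successive drifts converge uniformly to a field $v$. Their forces $\cE(V)$ converge to a field $g$ in $C([0,3];C^\alpha)$ for every $\alpha<1$. We set $f=(\PP g,0)$. Since $\PP$ is bounded on H\"older spaces, $\|f\|_{C([0,3];C^{\alpha_0})}\le\varepsilon$ if $r_0$ is small.

Suppose that Proposition~\ref{p:stage} was used at level $j$ in stage $k$. Afterwards the force receives at most two increments at each level $l\ge j+1$, each at most $r_l^{1/2}$ in $C^0$. Their sum is at most $4r_{j+1}^{1/2}\le2^{-K_j/4}$. So part (b) applies to the final force $g$ at every stage. In particular,
\begin{equation}\label{vconv}
v^{\nu_k}\to v\quad\text{in }C([0,3];L^2),\qquad\nu_k\int_0^3\|\nabla v^{\nu_k}\|_{L^2}^2\,dt\to0.
\end{equation}
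By (R2) and (a), for Lipschitz $\vartheta$ the functions $\vartheta\circ X_t^{-1}$ form a Cauchy sequence in $L^2$ along the successive flows, uniformly in $t$. By density they converge for every $\vartheta\in L^2$, uniformly in $t$ and on compact subsets of $L^2$. The limits $\cU_t\vartheta$ define linear isometries $\cU_t$ of $L^2(\TT^2)$.

Let $\iota$ be a root of generation $k$ and let $a\in H_k$. At each level exactly one descendant $\sigma$ of $\iota$ has $a\in U_\sigma$. The intervals of these descendants shrink to a point $\tau_\iota(a)$, the \emph{exchange time}. Set $\tau_\iota(J_ka)=\tau_\iota(a)$. The functions $\tau_\iota$ are measurable and have disjoint ranges. We write them as $\tau_0$ and $\tau_{k,i}$. For $t\in[0,3]$, put
\[
\Omega_k(t)=\{a:\ |\tau_\iota(a)-t|\le6\mu_k\text{ for some root $\iota$ of generation less than }k\}.
\]
By the choice of $\mu_k$, at most one slot present at the beginning of stage $k$ contributes to this set. So by (R3),
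\begin{equation}\label{sparse}
|\Omega_k(t)|\to0\qquad\text{as }k\to\infty.
\end{equation}

For any program $p$, define $\vartheta^p_t$ by starting from $\tin$ and performing, for each root $\iota$ of generation $k$ and each $a\in H_k$, the exchange with weight $p_\iota(a)$ on $(a,J_ka)$ at time $\tau_\iota(a)$. We take $\vartheta^p_t(a)$ right-continuous in $t$. This is well defined. Only finitely many $J_k$ are involved, each orbit of the group they generate sees finitely many exchanges, and simultaneous exchanges act on disjoint pairs.

\begin{proposition}\label{p:universal}
For every program $p$,
\[
\liminf_{k\to\infty}\ \sup_{t\in[0,3]}\|\theta^{\nu_k}(t)-\cU_t\vartheta^p_t\|_{L^2}=0.
\]
\end{proposition}

\begin{proof}
Let $j$ be so large that all roots of $p$ are present. Then $\vartheta^p_t=\vartheta_t^{p,j}$ unless $t\in I_\sigma$ for a slot $\sigma$ of level $j$ that descends from one of them. In that case the two functions differ only on $U_\sigma$ and its image under the involution. By (R3), $\vartheta_t^{p,j}\to\vartheta_t^p$ in $L^2$, uniformly in $t$. Each $\vartheta^{p,j}$ takes finitely many values in $L^2$, so $\{\vartheta^p_t\}_t$ is relatively compact. If $p$ is simple, the claim follows from Proposition~\ref{p:stage}(b) along the stages with $p^k=p$. For two programs,
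\[
\sup_t\|\vartheta^p_t-\vartheta_t^{p'}\|_{L^1}\le C\sum_\iota\|p_\iota-p'_\iota\|_{L^1},
\]
because this holds at each level by the contraction property. The general case follows by approximating the weights.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N=1/(2r_0)$, and take $f$ and $\nu_k$ from Section~\ref{sec:iteration}.

\step{The limits and the necessity of \eqref{admissible}.} The functions $\theta^{\nu_k}$ are uniformly bounded and are equicontinuous in time with values in $H^{-2}$. So weak convergence at every time implies convergence in $C_w([0,2];L^2)$. By \eqref{vconv}, every limit point has the form $u=(v,\theta)$, the products $v^\nu\otimes v^\nu$ and $v^\nu\theta^\nu$ pass to the limit, and $u$ is a bounded weak solution of the Euler equations. The energy equality for $v^{\nu_k}$ gives $W(t)=\|v(t)\|_{L^2}^2\le4\varepsilon^2$ for $t\le2$. With the energy equality for $\theta^{\nu_k}$, we find that along any subsequence
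\begin{equation}\label{DA}
D(t)=1-\lim\|\theta^{\nu_k}(t)\|_{L^2}^2,\qquad A(t)=1-\|\theta(t)\|_{L^2}^2,
\end{equation}
where the first limit exists exactly when $D(t)$ does. In particular $A\le1$, and \eqref{admissible} follows from \eqref{necessary}.

\step{Layers of energy.} Now let $(D,A)$ satisfy \eqref{admissible}. Extend both functions by zero on $[0,1)$, and by their values at $2$ on $(2,3]$. This preserves \eqref{admissible}. Assign to each label the number
\[
s(a)=\frac1{r_0}\int_0^{a_2\bmod r_0}2\sin^2(\pi y/r_0)\,dy.
\]
It is invariant under every $J_k$, lies in $(0,1)$ for almost every $a$, and satisfies
\begin{equation}\label{layers}
\int_{\{s(a)>c\}}\tin^2\,da=1-c,\qquad0\le c\le1.
\end{equation}
For $s\in(0,1)$, the set $O_s=\{t\in[0,3]:A(t)<s\}$ is relatively open and contains $[0,1)$. We will make the energy of a label $a$ visible in the weak limit when $t\in O_{s(a)}$, and keep it from being dissipated as long as $D(t)<s(a)$.

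\step{Times of visibility.} We define sets of times $\cO_k(a)$ by induction, starting with $\cO_0(a)=[0,\tau_0(a))$. For $k\ge1$, call the index $i$ \emph{selected} for $a$ if
\[
I^*_{k,i}:=[(i-5)\mu_k,(i+5)\mu_k]\subset O_{s(a)}\setminus\bigcup_{l<k}\big(\cO_l(a)\cup\cO_l(J_ka)\big).
\]
Let $\cO_k(a)$ be the union of the intervals $[\tau_{k,i}(a),\tau_{k,i+1}(a))$ over the selected $i$. Then $\cO_k(J_ka)=\cO_k(a)\subset O_{s(a)}$. For fixed $a$, the sets with different $k$ are at positive distance from each other. Put $\kappa(t,a)=k$ if $t\in\cO_k(a)$, and $\kappa(t,a)=\infty$ if there is no such $k$. We claim that for \emph{every} $t\in[0,2]$,
\begin{equation}\label{cover}
G:=\{a:\kappa(t,a)<\infty\}=\{a:s(a)>A(t)\}\quad\text{up to a null set}.
\end{equation}

The inclusion $\subset$ and the case $t=0$ are clear. Let $t>0$, $t\in O_{s(a)}$, and $a\notin G$. For all large $k$ there is $i$ with $\tau_{k,i}(a)\le t<\tau_{k,i+1}(a)$, and then
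\[
t\in I_{k,i}^*\subset[t-6\mu_k,t+6\mu_k]\subset O_{s(a)}.
\]
This index is not selected. So $I^*_{k,i}$ meets $\cO_l(b)$ for some $l<k$ and $b\in\{a,J_ka\}$. Either $t\in\cO_l(b)$, which forces $b=J_ka\in G$, or $I^*_{k,i}$ contains an exchange time of $b$ of generation $l$. Thus, for all large $k$,
\[
a\in(J_kG\setminus G)\cup\Omega_k(t)\cup J_k\Omega_k(t).
\]
The measure of this set tends to zero, by the continuity of translations in $L^1$ and by \eqref{sparse}. Fatou's lemma now proves \eqref{cover}.

\step{Times of dissipation.} Fix $m\ge1$. If $D(3)<s(a)$, put $\tau_m^\dagger(a)=\infty$. Otherwise let $t_s=\sup\{t:D(t)<s\}\in[1,2]$, where $s=s(a)$. Let $i_m(s)$ be the least index $i$ such that $((i-1)\mu_m,i\mu_m)$ is contained in
\[
(t_s,t_s+2\mu_m)\quad\text{if }D(t_s)<s,\qquad\qquad(t_s-2\mu_m,t_s)\quad\text{if }D(t_s)\ge s.
\]
Put $\tau^\dagger_m(a)=\tau_{m,i_m(s)}(a)$. For every $t$, including the jump points of $D$,
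\begin{equation}\label{alive}
\one_{\{t<\tau_m^\dagger(a)\}}\to\one_{\{D(t)<s(a)\}}\qquad\text{as }m\to\infty.
\end{equation}
The time $\tau_m^\dagger(a)$ comes after all the sets $\cO_k(a)$ with $k<m$. For $k=0$ this holds because $\tau_0\le\frac12$. For $k\ge1$, the inequality $D\le A$ gives $O_s\subset[0,t_s]$, so $\cO_k(a)$ ends before $t_s-4\mu_k$.

\step{The programs.} Let $w_k(a)=\pm1$ be the parity of the sum of the digits flipped by $J_1,\dots,J_k$. It is odd under these involutions and invariant under the others, and the $w_k$ are orthonormal. Fix $s_0\in(0,1)$, and let $\omega(a)=1$ if $s(a)>s_0$ and $\omega(a)=-1$ otherwise. Define
\[
\vartheta^m_t(a)=\tin(a)\,\one_{\{t<\tau_m^\dagger(a)\}}\times
\begin{cases}
1,&\kappa(t,a)=0,\\
\omega(a)w_{\kappa(t,a)}(a),&1\le\kappa(t,a)<m,\\
w_m(a),&\kappa(t,a)\ge m.
\end{cases}
\]
We claim that $\vartheta^m=\vartheta^p$ for the program whose only nonzero weights are the following.
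\begin{itemize}
\item $p_0=1$ where $w_m=-1$.
\item For $1\le k<m$: $p_{k,i}=1$ where $w_m=-\omega w_k$ and exactly one of $i-1,i$ is selected.
\item $p_{m,i}=\frac12$ where $i=i_m(s(a))$.
\end{itemize}
To see this, follow the finitely many exchanges on an orbit in chronological order. Just before $\tau_0(a)$, the labels $a$ and $J_0a$ carry the values of $\tin$, which are opposite. So the exchange multiplies both by $w_m$. At an endpoint of $\cO_k(a)=\cO_k(J_ka)$, where $1\le k<m$, both labels have to pass from $\tin w_m$ to $\tin\omega w_k$, or back. These two functions are odd under $J_k$, and their ratio is an invariant sign. So the exchange performs exactly this passage. Finally, just before $\tau_m^\dagger(a)$, the labels $a$ and $J_ma$ carry the opposite values of $\tin w_m$, and the weight $\frac12$ replaces both by zero. This proves the claim.

\step{Conclusion.} Fix $t\in[0,2]$. By \eqref{layers} and \eqref{alive}, $\|\vartheta_t^m\|_{L^2}^2\to1-D(t)$. The part of $\vartheta^m_t$ on $\{\kappa\ge m\}$ is the product of $w_m$ and a function that converges in $L^2$, so it tends weakly to zero. Hence
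\[
\vartheta_t^m\rightharpoonup\vartheta_t:=\tin\big(\one_{\{\kappa=0\}}+\omega w_\kappa\one_{\{1\le\kappa<\infty\}}\big),\qquad\|\vartheta_t\|_{L^2}^2=1-A(t),
\]
where the last identity follows from \eqref{layers} and \eqref{cover}. By Proposition~\ref{p:universal}, there are $k_1<k_2<\cdots$ with
\[
\sup_t\|\theta^{\nu_{k_m}}(t)-\cU_t\vartheta_t^m\|_{L^2}\le1/m.
\]
Linear isometries preserve norms and weak limits. Therefore, for every $t\in[0,2]$,
\[
\theta^{\nu_{k_m}}(t)\rightharpoonup\cU_t\vartheta_t,\qquad\|\theta^{\nu_{k_m}}(t)\|_{L^2}^2\to1-D(t),\qquad\|\cU_t\vartheta_t\|_{L^2}^2=1-A(t).
\]
By \eqref{DA}, this subsequence generates $(D,A)$ on $[0,2]$. At $t=\frac34$ we have $1\le\kappa<\infty$ almost everywhere, so different values of $s_0$ give different limits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strong}]
Apply Theorem~\ref{thm:main} with $A=D$. The limit $u$ is weakly continuous and has continuous norm, so $u\in C([0,2];L^2)$. The dissipation integrals are monotone in $t$ and converge pointwise to a continuous function, so they converge uniformly. The work of the force also converges uniformly, by \eqref{vconv}. Hence $\|u^\nu(t)\|_{L^2}^2\to\|u(t)\|_{L^2}^2$ uniformly along the subsequence. Since $\{u(t)\}_t$ is compact in $L^2$, we also have $(u^\nu(t),u(t))\to\|u(t)\|_{L^2}^2$ uniformly. Expanding $\|u^\nu(t)-u(t)\|_{L^2}^2$ completes the proof.
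\end{proof}

\end{document}
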